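# The sharp Kakeya–Nikodym exponent for Laplace eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension and for every subcritical $p$, we determine the optimal power with which the $L^2$ mass of an eigenfunction in geodesic tubes controls its $L^p$ norm. On surfaces we prove the endpoint $L^4$ inequality with no loss. In dimensions $n\ge3$ we improve the known power for every subcritical $p$. The improvement is by a factor $n-1$ when $p\ge 2(n+2)/n$.

## 1. Introduction

Let $(M,g)$ be a smooth compact boundaryless Riemannian manifold of dimension $n\ge2$. Let $-\Delta_g e_\lambda=\lambda^2e_\lambda$, with $\lambda\ge1$ and $\|e_\lambda\|_2=1$. Put
$$\mathcal N=\sup_\gamma\|e_\lambda\|_{L^2(\mathcal T_{\lambda^{-1/2}}(\gamma))},$$
where $\gamma$ runs over unit geodesic segments and $\mathcal T_{\lambda^{-1/2}}(\gamma)$ is the $\lambda^{-1/2}$-neighbourhood of $\gamma$. Sogge's estimate [S1] is
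$$\|e_\lambda\|_p\lesssim\lambda^{\delta(p)},\qquad \delta(p)=\frac{n-1}2\Big(\frac12-\frac1p\Big),\qquad 2\le p\le p_c:=\frac{2(n+1)}{n-1}.\tag{1.1}$$
Kakeya–Nikodym inequalities improve (1.1) when $\mathcal N$ is small.

### Previous results

For $n=2$, following Bourgain [B], Sogge [S2] proved
$$\|e_\lambda\|_4^4\le\varepsilon\lambda^{1/2}+C_\varepsilon\lambda^{1/2}\mathcal N^2+C,\qquad C_\varepsilon=O(\varepsilon^{-2}).\tag{1.2}$$
Blair and Sogge [BS1] obtained $\|e_\lambda\|_4^4\le C_\varepsilon\lambda^{1/2+\varepsilon}\mathcal N^2$ and raised the problem of removing the loss. In [BS2] they reduced $\lambda^\varepsilon$ to $(\log\lambda)^2$.

In all dimensions, Blair and Sogge [BS2] proved
$$\|e_\lambda\|_p\lesssim\lambda^{\delta(p)}\mathcal N^{\kappa_0(p)},\qquad \kappa_0(p)=\frac{2(n+1)}{(n-1)p}-1,\tag{1.3}$$
for $p_*<p<p_c$, where $p_*:=2(n+2)/n$. They left open the range $2n/(n-1)\le p\le p_*$.

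For $n\ge3$, Gao, Wu and Xi [GWX] proved (1.3) with a loss $\lambda^\varepsilon$ for $p\ge2\frac{3n+1}{3n-3}$, and for $p\ge2\frac{3n+2}{3n-2}$ in constant curvature. For smaller $p$ the best bounds came from interpolation with $L^2$. See [Bl] for a recent account.

### New results

**Theorem 1.** *If $n=2$, then*
$$\|e_\lambda\|_4^4\le C\lambda^{1/2}\mathcal N^2 .$$

Thus (1.2) holds with $\varepsilon=0$. For general $n$, define
$$\kappa(p)=\begin{cases}1-\dfrac2p,&2\le p\le p_*,\\[2mm] \dfrac{2(n+1)}p-(n-1)=(n-1)\kappa_0(p),&p_*\le p\le p_c.\end{cases}$$

**Theorem 2.** *Let $n\ge2$ and $2<p<p_c$. For every $\varepsilon>0$,*
$$\|e_\lambda\|_p\le C_{M,p,\varepsilon}\,\lambda^{\delta(p)}\,\mathcal N^{\kappa(p)-\varepsilon}.$$
*If $n=2$, one may take $\varepsilon=0$. The inequality fails for every exponent larger than $\kappa(p)$: on the flat torus if $p\le p_*$, and on the round sphere if $p\ge p_*$.*

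There is no loss in $\lambda$, so Theorem 2 is effective even when $\mathcal N$ decays only logarithmically. We do not know whether $\varepsilon=0$ is allowed for $n\ge3$.

For $n\ge3$ we have $\kappa(p)>\kappa_0(p)$ when $2n/(n-1)<p<p_c$, with equality at $p=2n/(n-1)$ and the reverse inequality below it. This gives the following.

**Corollary.** *For $n\ge3$, (1.3) holds without loss for $2n/(n-1)<p<p_c$. It holds with a loss $\mathcal N^{-\varepsilon}$ at $p=2n/(n-1)$, and it fails on the torus for smaller $p$.*

The range in [GWX] on general manifolds is optimal for a *microlocal* version of $\mathcal N$. This does not conflict with the Corollary. The quantity $\mathcal N$ also counts the mass of waves that cross a tube transversally, and our proof uses that mass.

For example, at $n=3$ and $p=10/3$ the exponent improves from $1/5$ to $2/5-\varepsilon$. For Hecke–Maass forms on compact arithmetic congruence hyperbolic 3-manifolds, Hou's bound $\mathcal N\lesssim\lambda^{-1/20+\varepsilon}$ (see [GWX, §1.2]) now gives $\|e_\lambda\|_{10/3}\lesssim\lambda^{1/5-1/50+\varepsilon}$. The bound in [GWX] is $\lambda^{1/5-1/100+\varepsilon}$.

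### Method

Theorem 1 follows from a lossless variable coefficient version of the biorthogonality argument of Fefferman [F] and Córdoba [C].

For Theorem 2 we estimate $\int|u_1|^2|u_2|^{4/n}$, where $u_1,u_2$ are waves with separated directions. We treat the second factor as a weight. At each scale this weight is nearly constant in the direction of $u_2$, so decoupling can be applied to $u_1$ *in one dimension less*.

The argument draws on several known ideas:

- refined decoupling [GIOW] and its weighted formulation [CIW];
- freezing coefficients at small scales [BHS];
- reduction to nearly parallel directions, as in [G];
- a broad–narrow decomposition [BG].

Besides (1.1) and standard semiclassical analysis [Z], the only result used without proof is the following.

**Decoupling theorem** (Bourgain–Demeter [BD]). *Let $d\ge2$. Let $F_i$ be functions on $\mathbb R^d$ with Fourier supports in the $O(L^{-2})$-neighbourhoods of boundedly overlapping $O(L^{-1})$-caps of a fixed compact piece of an elliptic paraboloid. Then*
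$$\Big\|\sum F_i\Big\|^2_{\frac{2(d+1)}{d-1}}\le C_\varepsilon L^\varepsilon\sum\|F_i\|^2_{\frac{2(d+1)}{d-1}}.$$

**Conventions.** Throughout, $d=n-1$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. Implicit constants never depend on $\lambda$ or $e_\lambda$. They depend on the parameter $K$ of §3 only where we say so. An *amplitude* is a function whose derivatives are all bounded uniformly in $\lambda$.

Covering $M$ by $\lambda^{-1/2}$-balls gives $\lambda^{-n/4}\lesssim\mathcal N\le1$. So we may assume that $\lambda$ is large and discard $O(\lambda^{-\infty})$ errors.

## 2. A local representation

Fix $\rho\in S^*M$. Choose Fermi coordinates $z=(t,x)\in\mathbb R\times\mathbb R^d$ in which $g=dt^2+g_t(x,dx)$, $g_0(0)=I$, and $\rho$ is the covector $dt$ at $z=0$. Near the origin, solve
$$\partial_t\phi=(1-|\partial_x\phi|_{g_t}^2)^{1/2},\qquad\phi(0,x,\xi)=x\cdot\xi .$$
Then $\phi=t+x\cdot\xi-\frac12t|\xi|^2+O(|(z,\xi)|^4)$. We work in $|z|,|\xi|\le10r$, with $r$ small and fixed.

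A *$\xi$-ray* is a level curve of $z\mapsto\partial_\xi\phi(z,\xi)$, parametrized by $t$. Differentiating $|\nabla_g\phi|^2=1$ in $\xi$ shows that it is an integral curve of $\nabla_g\phi$, hence a geodesic. Its velocity $V(z,\xi)=dx/dt$ satisfies $V=O(r)$ and $\partial_\xi V=I+O(r)$.

The *coordinates adapted to $\xi_0$* are $(t,y)$, where $y=\partial_\xi\phi(z,\xi_0)$. In these coordinates Taylor's formula gives
$$\phi(z,\xi_0+\zeta)=\phi(z,\xi_0)+y\cdot\zeta+\tfrac12R(t,y,\zeta)\zeta\cdot\zeta,\qquad\partial_tR=-I+O(r),\tag{2.1}$$
with $R$ symmetric. Along a $\xi'$-ray,
$$\frac{dy}{dt}=\partial_x\partial_\xi\phi(z,\xi_0)\big(V(z,\xi')-V(z,\xi_0)\big)=\mathcal B(z)(\xi'-\xi_0),\qquad \mathcal B=I+O(r).\tag{2.2}$$
The matrices $R$ and $\mathcal B$ are smooth, uniformly in $\xi_0$ and $\xi'$.

**Lemma 3.** *There is $f\in C_c^\infty(\{|\xi|<r\})$ with $\|f\|_2\lesssim1$ and the following properties.*

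*(i) There are amplitudes $c_0,c_1$ supported in $|x|,|\xi|<r$ such that, uniformly for $|t|\le3r$,*
$$f(\xi)=\lambda^{d/2}\sum_{m=0}^1\int e^{-i\lambda\phi(t,x,\xi)}c_m(t,x,\xi)\,(\lambda^{-1}D_t)^me_\lambda(t,x)\,dx+O(\lambda^{-\infty}).$$

*(ii) Let $\mathcal A$ be a semiclassical pseudodifferential operator of order zero, with $h=\lambda^{-1}$, microsupported sufficiently near $\rho$. Then $\mathcal Ae_\lambda=u+O_{L^\infty}(\lambda^{-\infty})$, where*
$$u(z)=\lambda^{d/2}\int e^{i\lambda\phi(z,\xi)}a(z,\xi)f(\xi)\,d\xi\tag{2.3}$$
*and $a$ is an amplitude supported in $|z|<r$.*

*Proof.* Solve the WKB transport equations along the rays, with initial data supported in $|x|,|\xi|<r/2$ and equal to $1$ near the origin. This gives an amplitude $b$, supported in $|x|,|\xi|<r$ for $|t|\le4r$, such that $\Phi_\xi=e^{i\lambda\phi}b$ satisfies $(\Delta_g+\lambda^2)\Phi_\xi=O(\lambda^{-\infty})$. By Green's formula,
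$$\lambda^{d/2}\int\Big(\overline{\Phi_\xi}\,\lambda^{-1}D_te_\lambda+\overline{\lambda^{-1}D_t\Phi_\xi}\;e_\lambda\Big)\sqrt{\det g_t}\,dx$$
is independent of $t$ up to $O(\lambda^{-\infty})$. Let $f(\xi)$ be its value at $t=0$. This proves (i), with $c_m=1+O(\lambda^{-1})$ at the origin.

Since $\det\partial_x\partial_\xi\phi\ne0$, the operators in (i) are uniformly bounded on $L^2(\mathbb R^d)$. Averaging in $t$ and using $\|\nabla e_\lambda\|_2=\lambda$ gives $\|f\|_2\lesssim1$.

Let $\chi\in C_c^\infty(\{|z|<r\})$ equal $1$ near $0$, and let $u_0$ be (2.3) with $a=\chi$. Inserting (i), with the same $t$, gives
$$u_0=Ee_\lambda+O(\lambda^{-\infty}),\qquad E=E_0+E_1\lambda^{-1}D_t.$$
Here $E_m$ acts in $x$, with kernel
$$\chi(t,x)\lambda^d\int e^{i\lambda(\phi(t,x,\xi)-\phi(t,x',\xi))}c_m(t,x',\xi)\,d\xi .$$
Write the phase as $\lambda(x-x')\cdot\eta$ and change variables from $\xi$ to $\eta$. This shows that $E_m$ is a semiclassical pseudodifferential operator in $x$, depending smoothly on $t$.

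The principal symbol of $E$ at $\rho$ is $2(2\pi)^d\neq0$. So the elliptic parametrix gives $\mathcal A=\mathcal A'E+O(\lambda^{-\infty})$, with $\mathcal A'$ microsupported near $\rho$ and its kernel supported in $|z|,|z'|<r$. Finally, stationary phase gives $\mathcal A'(\chi e^{i\lambda\phi})=ae^{i\lambda\phi}$ with $a$ an amplitude. ∎

The eigenfunction is microlocalized on the compact set $S^*M$. By a finite microlocal partition of unity, it suffices to prove our upper bounds for the function $u$ in (2.3).

## 3. Size functions

Let $K$ be a large integer, independent of $\lambda$. Put
$$\sigma_j=K^{j+1}\lambda^{-1/2},\qquad\ell_j=(\lambda\sigma_j^2)^{-1}=K^{-2j-2},\qquad0\le j\le J,$$
where $J$ is the largest integer with $\sigma_J\le K^{-2}$. A *level $j$ cube* $\tau$ is a cube of the grid $\sigma_j\mathbb Z^d$. We write $\xi_\tau$ for its centre. We consider only cubes whose double meets $\{|\xi|<r\}$.

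Let $\psi_\alpha$ be a smooth partition of unity indexed by the level $0$ cubes. We take it to consist of rescaled translates of one function, with $\psi_\alpha$ supported in $2\alpha$. Put
$$f_\tau=\sum_{\alpha\subset\tau}\psi_\alpha f,$$
which is supported in $2\tau$. Let $u_\tau$ be (2.3) with $f_\tau$ in place of $f$.

On $\mathbb R^d$ let $\omega(v)=\langle v\rangle^{-2n}$ and $\omega_s=s^{-d}\omega(\cdot/s)$. For a cube $\tau$ of side $\sigma$ and $F$ supported in $2\tau$, define
$$[F]_\tau^2=\int\Big|\int e^{iv\cdot\xi/\sigma}F(\xi)\,d\xi\Big|^2\omega(v)\,dv .$$
This is a rescaled $H^{-n}$ norm:
$$[F]_\tau=c\sup_{\|\chi\|_{H^n}=1}\Big|\int F(\xi)\,\chi\Big(\frac{\xi-\xi_\tau}\sigma\Big)d\xi\Big|.\tag{3.1}$$
Consequently, for smooth $m$ and smooth real $\Psi$,
$$\begin{aligned}\Big|\int mF\Big|&\lesssim\max_{|\beta|\le n}\|(\sigma\partial)^\beta m\|_{L^\infty(3\tau)}\,[F]_\tau,\\ [e^{i\Psi}F]_\tau&\lesssim\Big(1+\max_{1\le|\beta|\le n}\|(\sigma\partial)^\beta\Psi\|_{L^\infty(3\tau)}\Big)^n[F]_\tau.\end{aligned}\tag{3.2}$$
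Our substitute for $|u_\tau|^2$ is
$$G_\tau(z)=\lambda^d\,[e^{i\lambda\phi(z,\cdot)}f_\tau]_\tau^2 .$$

**Lemma 4.** *Let $\tau$ have level $j$ and side $\sigma=\sigma_j$. The following hold with constants independent of $K$ and $j$.*

*(a) $|u_\tau|^2\lesssim G_\tau$.*

*(b) $G_\tau(t,x)\approx G_\tau(t,x')$ if $|x-x'|\lesssim(\lambda\sigma)^{-1}$.*

*(c) $G_\tau(z)\approx G_\tau(z')$ if $z,z'$ lie on one $\xi'$-ray and $|t-t'|(\sigma+|\xi'-\xi_\tau|)\lesssim(\lambda\sigma)^{-1}$.*

*(d) If $j\ge1$ and $\alpha$ runs over the level $j-1$ cubes in $\tau$, then*
$$\operatorname*{avg}_{|x'-x|\le CK/(\lambda\sigma)}G_\tau(t,x')\lesssim\sum_\alpha G_\alpha(t,x).$$

*Proof.* Part (a) follows from (3.2). For (b) and (c), apply (3.2) to $\pm\Psi$, where $\Psi=\lambda(\phi(z',\cdot)-\phi(z,\cdot))$. All derivatives of $\Psi$ are $O(\lambda|z-z'|)$, and in (c) we also have $\nabla\Psi(\xi')=0$.

For (d), let
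$$h_\alpha(v)=\lambda^{d/2}\int e^{iv\cdot\xi/\sigma+i\lambda\phi(t,x,\xi)}f_\alpha(\xi)\,d\xi,$$
so that $G_\alpha(t,x)=\int|h_\alpha|^2\omega_K$. Since $\sigma^2\lambda|x-x'|\lesssim K\sigma\le1$, (3.2) lets us replace $\Psi$ by its linearization at $\xi_\tau$. Thus
$$G_\tau(t,x')\approx\int\Big|\sum h_\alpha(v+v')\Big|^2\omega(v)\,dv,\qquad v'=\sigma\nabla\Psi(\xi_\tau).$$
The average in $x'$ is dominated by an average over $|v'|\lesssim K$, and hence by $\int|\sum h_\alpha|^2\omega_K$.

The weight $\omega_K$ is comparable to a function with Fourier support in $B(0,1/K)$. To see this, convolve $\omega$ with a nonnegative band-limited Schwartz function and rescale. The $h_\alpha$ have Fourier supports in boundedly overlapping cubes of side $2/K$. So only $O(1)$ cross terms survive for each $\alpha$, which proves (d). ∎

In the rest of this section $\alpha$ has level $0$, and constants may depend on $K$. Put $\mu_\alpha(y)=\lambda^d|\int e^{i\lambda y\cdot\xi}f_\alpha\,d\xi|^2$. Following a $\xi_\alpha$-ray to $t=0$ and using Lemma 4(c), we get
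$$G_\alpha(z)\approx(\mu_\alpha*\omega_{\lambda^{-1/2}})\big(\partial_\xi\phi(z,\xi_\alpha)\big),\qquad\int\mu_\alpha=(2\pi)^d\|f_\alpha\|_2^2.\tag{3.3}$$
Also $\sum_\alpha\|f_\alpha\|_2^2\lesssim1$.

**Lemma 5.** *Let $\gamma(t)$, $|t|\le3r$, be a $\xi'$-ray that meets $\{|z|\le2r\}$, where $|\xi'|\le2r$. Then, for $\theta>0$,*
$$\sum_\alpha\int G_\alpha(\gamma(t))\,dt\lesssim_K\lambda^{d/2}\mathcal N^2,\tag{3.4}$$
$$\sum_{|\xi_\alpha-\xi'|\ge\theta}\int G_\alpha(\gamma(t))\,dt\lesssim_K\lambda^{d/2}(\lambda^{1/2}\theta)^{-1}.\tag{3.5}$$

*Proof.* If $|\xi_\alpha-\xi'|\ge\theta$, then by (2.2) the component of $y(t)=\partial_\xi\phi(\gamma(t),\xi_\alpha)$ in the direction $\xi'-\xi_\alpha$ has derivative $\gtrsim\theta$. Hence, for every $y'$,
$$\int\omega_{\lambda^{-1/2}}(y(t)-y')\,dt\lesssim\lambda^{d/2}(\lambda^{1/2}\theta)^{-1}.$$
With (3.3), this gives (3.5).

For (3.4), fix $z=(t,x)$ and put $\varrho(x')=\langle\lambda^{1/2}(x-x')\rangle^{-n}$. We claim that
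$$\sum_\alpha G_\alpha(z)\lesssim\lambda^{d/2}\int_{|x'|<r}\big(|e_\lambda|^2+|\lambda^{-1}D_te_\lambda|^2\big)(t,x')\,\varrho(x')\,dx'+O(\lambda^{-\infty}).\tag{3.6}$$
Choose $\chi_\alpha$ attaining the supremum in (3.1) for $G_\alpha(z)$, and insert Lemma 3(i) at time $t$. Since $\lambda^d\sigma_0^d\approx\lambda^{d/2}$,
$$G_\alpha(z)^{1/2}\lesssim\lambda^{d/2}\sum_m\Big|\int e^{-i\lambda\phi(t,x',\xi_\alpha)}k_{\alpha,m}(x')\,(\lambda^{-1}D_t)^me_\lambda(t,x')\,dx'\Big|+O(\lambda^{-\infty}).$$
Here, with $\xi=\xi_\alpha+\sigma_0\eta$,
$$k_{\alpha,m}(x')=\int e^{i\Psi}\,\psi_\alpha(\xi)\,c_m(t,x',\xi)\,\chi_\alpha(\eta)\,d\eta,$$
$$\Psi=\lambda\big(\phi(t,x,\xi)-\phi(t,x',\xi)-\phi(t,x,\xi_\alpha)+\phi(t,x',\xi_\alpha)\big).$$

We have $|\nabla_\eta\Psi|\approx\lambda^{1/2}|x-x'|$, and the higher $\eta$-derivatives are $O(\lambda^{1/2}|x-x'|)$. For $\beta\ne0$, the function $(\lambda^{-1/2}\partial_{x'})^\beta\Psi$ is bounded together with its $\eta$-derivatives. So $n$ integrations by parts in $\eta$ give
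$$|(\lambda^{-1/2}\partial_{x'})^\beta k_{\alpha,m}|\lesssim_\beta\varrho\qquad\text{for all }\beta.$$

Fix $m$ and set $F_\alpha=e^{-i\lambda\phi(t,\cdot,\xi_\alpha)}k_{\alpha,m}\varrho^{-1/2}$. Integration by parts in $x'$ gives
$$|\langle F_\alpha,F_{\alpha'}\rangle|\lesssim\lambda^{-d/2}\langle\lambda^{1/2}(\xi_\alpha-\xi_{\alpha'})\rangle^{-n}.$$
As $n>d$, Schur's test yields $\sum_\alpha|\int F_\alpha h|^2\lesssim\lambda^{-d/2}\|h\|_2^2$. Taking $h=\varrho^{1/2}(\lambda^{-1}D_t)^me_\lambda$ on $|x'|<r$ proves (3.6).

Now integrate (3.6) along $\gamma$. In the coordinates adapted to $\xi'$ we have $\gamma=\{y=y_0\}$ and $\varrho\approx\langle\lambda^{1/2}(y-y_0)\rangle^{-n}$. Split $y$-space into cubes $Q$ of side $c\lambda^{-1/2}$, with $c$ small. Each relevant set $[-3r,3r]\times Q$ lies within $\frac12\lambda^{-1/2}$ of a unit geodesic. By Caccioppoli's inequality, the integral of $|e_\lambda|^2+|\lambda^{-1}\nabla e_\lambda|^2$ over this set is $O(\mathcal N^2)$. The weights are summable over $Q$ because $n>d$. ∎

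## 4. Proof of Theorem 1

Here $d=1$. Fix $K$ and let constants depend on it. Write $\sigma=\sigma_0$ and index the level $0$ intervals by consecutive integers.

For $\alpha_1\le\alpha_2$ and $\alpha_3\le\alpha_4$, put $\Delta=|\alpha_1-\alpha_3|+|\alpha_2-\alpha_4|$. We claim that
$$\Big|\int u_{\alpha_1}u_{\alpha_2}\overline{u_{\alpha_3}u_{\alpha_4}}\,dz\Big|\lesssim\langle\Delta\rangle^{-3}\int_{|z|<r}\prod_{i=1}^4G_{\alpha_i}^{1/2}\,dz.\tag{4.1}$$

For $\Delta=0$ this follows from Lemma 4(a). Otherwise let $N=\max\alpha_i-\min\alpha_i\ge1$, so that $\sigma N\lesssim r$. Use the coordinates adapted to $\xi_{\alpha_1}$ and put
$$\Theta(k)=\lambda\big(\phi(z,\xi_{\alpha_1}+\sigma k)-\phi(z,\xi_{\alpha_1})\big),\qquad Z_1=\frac{\partial_y}{\lambda\sigma},\qquad Z_2=\frac{\partial_t}{\lambda\sigma^2N}.$$
By (2.1),
$$P(k):=Z_1\Theta=k+\tfrac12\sigma k^2\,\partial_yR(t,y,\sigma k),\qquad Q(k):=Z_2\Theta=\frac{k^2}{2N}\,\partial_tR(t,y,\sigma k).$$
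For $|k|\le N+2$ we therefore have
$$P'=1+O(r),\qquad P''=O(r/N),\qquad Q'=O(1),\qquad Q''=-N^{-1}(1+O(r)).\tag{4.2}$$
Moreover, every $k$-derivative of positive order of $Z^\beta P$ and $Z^\beta Q$ is bounded.

Let $k_i=\alpha_i-\alpha_1$ and write $u_{\alpha_i}=e^{i\lambda\phi(z,\xi_{\alpha_i})}U_i$. The phase in the integral defining $U_i$ is $\Theta(k)-\Theta(k_i)$, with $|k-k_i|\le1$. So applying $Z^\beta$ to $U_i$ only replaces $a$ by a function with bounded $k$-derivatives. By (3.2),
$$|Z^\beta U_i|\lesssim_\beta G_{\alpha_i}^{1/2}.$$
The remaining phase in (4.1) is
$$\Phi=\Theta(k_1)+\Theta(k_2)-\Theta(k_3)-\Theta(k_4).$$
It satisfies $|Z^\beta\Phi|\lesssim\Delta$ for $\beta\neq0$. Thus (4.1) follows from three integrations by parts, once we show
$$|Z_1\Phi|+|Z_2\Phi|\gtrsim\Delta.\tag{4.3}$$

Fix $z$. By (4.2), $\mathcal F=Q\circ P^{-1}$ satisfies $|\mathcal F'|\lesssim1$ and $-\mathcal F''\approx1/N$. With $P_i=P(k_i)$,
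$$Z_1\Phi=(P_1-P_3)+(P_2-P_4),\qquad Z_2\Phi=m_1(P_1-P_3)+m_2(P_2-P_4),$$
where $m_i=\int_0^1\mathcal F'(sP_i+(1-s)P_{i+2})\,ds$. The $m_i$ are bounded, and
$$m_1-m_2\gtrsim\frac{(k_2-k_1)+(k_4-k_3)}N .$$
If this fraction is at least $1$, the linear system above has a bounded inverse, and (4.3) follows. Otherwise $[k_1,k_2]$ and $[k_3,k_4]$ are disjoint. Then $P_1-P_3$ and $P_2-P_4$ have the same sign, so $|Z_1\Phi|\approx\Delta$. This proves (4.3), and hence (4.1).

Let $S=\sum_\alpha G_\alpha$. Expand $\int|u|^4$ and apply (4.1). For each fixed $(\alpha_1-\alpha_3,\alpha_2-\alpha_4)\in\mathbb Z^2$, Cauchy–Schwarz bounds the sum of $\prod G_{\alpha_i}^{1/2}$ by $S^2$. Since $\langle\Delta\rangle^{-3}$ is summable over $\mathbb Z^2$,
$$\int|u|^4\lesssim\int_{|z|<r}S^2=\sum_\alpha\int_{|z|<r}G_\alpha S.$$
In the term with index $\alpha$, integrate first along the $\xi_\alpha$-rays. By (3.3) and (3.4), this term is $\lesssim\|f_\alpha\|_2^2\,\lambda^{1/2}\mathcal N^2$. Summing in $\alpha$ proves Theorem 1. ∎

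## 5. A weighted inequality for the paraboloid

From now until the end of §6, let $n\ge3$. Put
$$q=\frac n2,\qquad q'=\frac n{n-2},\qquad\text{so that }\ 2q'=\frac{2(d+1)}{d-1}.$$
Write $\mathbf x=(s,X)\in\mathbb R\times\mathbb R^d$, and let $A$ be symmetric with $\|A+I\|\le\frac12$.

In this section $\alpha$ runs over the $K^d$ subcubes of side $1/K$ of $[-\frac12,\frac12]^d$, with centres $\eta_\alpha$. Given $h_\alpha\in L^2$ supported in $2\alpha$, define
$$F_\alpha(\mathbf x)=\int e^{i(X\cdot\eta+\frac s2A\eta\cdot\eta)}h_\alpha(\eta)\,d\eta,\qquad F=\sum_\alpha F_\alpha,$$
$$\Gamma=|F|^2*\omega,\qquad\Gamma_\alpha=|F_\alpha|^2*\omega_K,$$
with convolution in $X$ only. Put
$$|\mathbf x|_\alpha=K^{-2}|s|+K^{-1}|X+sA\eta_\alpha|.$$
Let $\mathbb T_\alpha$ be the tiling of $\mathbb R^n$ by the tubes
$$\big\{\mathbf x:\ (K^{-2}s,\,K^{-1}(X+sA\eta_\alpha))\in m+[0,1)^n\big\},\qquad m\in\mathbb Z^n.$$

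**Proposition 6.** *Let $\nu\in\mathbb R^d$ be a unit vector. Let $w,w^*\ge0$ be bounded and compactly supported, with*
$$w(s,X+b\nu)\le w^*(s,X)\qquad\text{for all }(s,X)\text{ and }|b|\le K.\tag{5.1}$$
*Then, for every $\varepsilon>0$,*
$$\int\Gamma w\le C_\varepsilon K^\varepsilon\sum_\alpha\sum_{T\in\mathbb T_\alpha}\Big(\operatorname*{avg}_T\,(w^*)^q\Big)^{1/q}\int_T\Gamma_\alpha,\tag{5.2}$$
*where $C_\varepsilon$ depends only on $n$ and $\varepsilon$.*

For general weights the corresponding exponent is $(n+1)/2$; see [CIW]. Hypothesis (5.1) lowers it to $n/2$.

*Proof.* Discard the $\alpha$ with $h_\alpha=0$. Call a positive function $D$ *$\alpha$-moderate* if
$$D(\mathbf x+\mathbf x')\le C(1+|\mathbf x'|_\alpha)^CD(\mathbf x),$$
with $C$ depending only on $n$. By (3.2),
$$|F_\alpha|^2\lesssim\Gamma_\alpha,\qquad\Gamma_\alpha(\mathbf x+\mathbf x')\lesssim(1+|\mathbf x'|_\alpha)^{2n}\,\Gamma_\alpha(\mathbf x).\tag{5.3}$$
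Sort the indices into *strips* $\mathcal P$ according to the value of $\lfloor K\eta_\alpha\cdot\nu\rfloor$, and put $F_{\mathcal P}=\sum_{\alpha\in\mathcal P}F_\alpha$.

**Step 1: refined decoupling in a strip.** Let $D_\alpha$ be $\alpha$-moderate and let $D=\sum_{\alpha\in\mathcal P}D_\alpha$. We show that
$$\int|F_{\mathcal P}|^{2q'}D^{1-q'}\le C_\varepsilon K^\varepsilon\sum_{\alpha\in\mathcal P}\int|F_\alpha|^{2q'}D_\alpha^{1-q'}.\tag{5.4}$$

Take a large integer $L$ and subdivide the unit cube $L$-adically into half-open cubes. For such a cube $Q$, let $F_Q$ and $D_Q$ be the sums over $\alpha\in\mathcal P$ with $\eta_\alpha\in Q$. Ignore cubes for which these sums are empty. Put
$$I(Q)=\int|F_Q|^{2q'}D_Q^{1-q'}.$$

Suppose $Q$ has centre $\eta_Q$ and side $\varsigma\ge L^2/K$, and let $Q'$ run over its children. Tile $\mathbb R^n$ by translates $B$, with centres $\mathbf x_B$, of
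$$B_0=\{|s|\le L^2\varsigma^{-2},\ |X+sA\eta_Q|_\infty\le L^2\varsigma^{-1}\}.$$
Let $\chi_B$ be Schwartz cutoffs adapted to these boxes, with $|\chi_B|\ge1$ on $B$ and Fourier support in the dual box.

Rescale $Q$ parabolically to unit size. The frequencies $\eta$ of $F_Q$ then lie within $O(1/L)$ of a hyperplane. By a bounded affine change of $\eta$, with the corresponding change of $\mathbf x$, we may assume that $A=-I$ and that the hyperplane is $\eta_d=0$.

Now $\eta_d^2=O(L^{-2})$. So on each slice $X_d=\text{const}$, the functions $\chi_BF_{Q'}$ satisfy the hypothesis of the decoupling theorem in $\mathbb R^d$. Integrating over the slices and using Minkowski's inequality gives
$$\|F_Q\|^2_{L^{2q'}(B)}\le C_\varepsilon L^\varepsilon\sum_{Q'}\|\chi_BF_{Q'}\|_{2q'}^2 .$$
Hölder's inequality, in the form $(\sum a_i)^{q'}(\sum b_i)^{1-q'}\le\sum a_i^{q'}b_i^{1-q'}$, then gives
$$D_Q(\mathbf x_B)^{1-q'}\int_B|F_Q|^{2q'}\le C_\varepsilon L^{q'\varepsilon}\sum_{Q'}D_{Q'}(\mathbf x_B)^{1-q'}\int|\chi_BF_{Q'}|^{2q'}.$$

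Since $L^2/\varsigma\le K$, we have $|\mathbf x|_\alpha\lesssim1$ on $B_0$ whenever $\eta_\alpha\in Q$. Hence $D_Q\approx D_Q(\mathbf x_B)$ on $B$, and
$$\sum_BD_{Q'}(\mathbf x_B)^{1-q'}|\chi_B|^{2q'}\lesssim D_{Q'}^{1-q'}.$$
Summing over $B$ gives $I(Q)\le C_\varepsilon L^{q'\varepsilon}\sum_{Q'}I(Q')$.

Fix $L$ so that $C_\varepsilon\le L^\varepsilon$, and iterate until the side is less than $L^2/K$. This takes at most $\log K/\log L$ steps. A final cube contains $O_L(1)$ indices, and there we use the triangle inequality and $D_Q\ge D_\alpha$. After renaming $\varepsilon$, this proves (5.4).

**Step 2: the weighted estimate in a strip.** We may assume $\int w^*>0$. With $\mathbf x_T$ the centre of $T$, set
$$m_\alpha(\mathbf x)=\sum_{T\in\mathbb T_\alpha}\Big(\operatorname*{avg}_T\,(w^*)^q\Big)^{1/q}(1+|\mathbf x-\mathbf x_T|_\alpha)^{-4n},\qquad D_\alpha=\Gamma_\alpha m_\alpha^{1-q}.$$
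Both functions are $\alpha$-moderate, and $\operatorname{avg}_T(w^*)^q\lesssim\inf_Tm_\alpha^q$. Using (5.3) and $(q-1)(q'-1)=1$, we obtain
$$\int D_\alpha(w^*)^q\lesssim\int\Gamma_\alpha m_\alpha,\qquad\int|F_\alpha|^{2q'}D_\alpha^{1-q'}\lesssim\int\Gamma_\alpha m_\alpha .$$
By Hölder's inequality and (5.4),
$$\int|F_{\mathcal P}|^2w^*\le\Big(\int|F_{\mathcal P}|^{2q'}D^{1-q'}\Big)^{1/q'}\Big(\int D\,(w^*)^q\Big)^{1/q}\le C_\varepsilon K^\varepsilon\sum_{\alpha\in\mathcal P}\int\Gamma_\alpha m_\alpha .$$
By (5.3), $\int\Gamma_\alpha(\mathbf x)(1+|\mathbf x-\mathbf x_T|_\alpha)^{-4n}d\mathbf x\lesssim\int_T\Gamma_\alpha$. Therefore
$$\int|F_{\mathcal P}|^2w^*\le C_\varepsilon K^\varepsilon\sum_{\alpha\in\mathcal P}\sum_{T\in\mathbb T_\alpha}\Big(\operatorname*{avg}_T\,(w^*)^q\Big)^{1/q}\int_T\Gamma_\alpha.\tag{5.5}$$

**Step 3: summing the strips.** Let $\chi\in\mathcal S(\mathbb R)$ have compact Fourier support, with $|\chi|\ge1$ on $[-1,1]$. The functions $b\mapsto\chi(b/K)F_{\mathcal P}(s,X+b\nu)$ have boundedly overlapping Fourier supports. By (5.1) and Plancherel's theorem in $b$,
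$$\begin{aligned}\int|F|^2w&\le\int w^*(s,X)\operatorname*{avg}_{|b|\le K}|F(s,X+b\nu)|^2\,d\mathbf x\\&\lesssim\sum_{\mathcal P}\int|\chi(b/K)|^2\int|F_{\mathcal P}(s,X+b\nu)|^2\,w^*(s,X)\,d\mathbf x\,\frac{db}K .\end{aligned}$$
Translating the $F_\alpha$ amounts to modulating the $h_\alpha$, so (5.5) applies to the inner integral. By (5.3), the translation changes $\Gamma_\alpha$ by a factor $O(\langle b/K\rangle^{2n})$, which $\chi$ absorbs.

This proves (5.2) with $|F|^2$ in place of $\Gamma$. Apply that inequality to all translates of $F$ in $X$, and integrate against $\omega$. Since $\omega_K*\omega\lesssim\omega_K$, we obtain (5.2). ∎

## 6. The bilinear estimate

We return to the notation of §3. Call a pair $\tau_1,\tau_2$ of level $k$ cubes *admissible* if
$$K\sigma_k\le|\xi_{\tau_1}-\xi_{\tau_2}|\le3K^2\sigma_k .$$

**Proposition 7.** *Let $\varepsilon>0$, and let $K$ be sufficiently large in terms of $\varepsilon$. For every admissible pair of level $k$,*
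$$\int|u_{\tau_1}|^2|u_{\tau_2}|^{4/n}\lesssim_KK^{2\varepsilon k}\,\lambda^{d/n}\min(\mathcal N^2,K^{-k})^{2/n}\sum_{\alpha\subset\tau_1,\ \text{level }0}\|f_\alpha\|_2^2 .$$

*Proof.* For $0\le j\le k$, let $W_j=\sum G_{\tau'}$, summed over the level $j$ cubes $\tau'\subset\tau_2$. For a level $j$ cube $\tau\subset\tau_1$, let $\gamma_{z,\tau}$ be the $\xi_\tau$-ray through $z=(t,x)$. Define
$$w_\tau(z)=\Big(\frac1{\ell_j}\int_{|t'-t|\le2\ell_j}W_j(\gamma_{z,\tau}(t'))\,dt'\Big)^{1/q},\qquad\Lambda_j=\sum_{\tau\subset\tau_1,\ \text{level }j}\ \int_{\Omega_j}G_\tau w_\tau\,dz,$$
where $\Omega_j=\{|z|<(1+2^{-j})r\}$.

At the top level, Lemma 4(a),(c) give $|u_{\tau_2}|^2\lesssim G_{\tau_2}\lesssim_Kw_{\tau_1}^q$. So the integral to be estimated is $\lesssim_K\Lambda_k$.

At level $0$, Lemma 5 with $\theta=\sigma_k$, together with (3.3), gives
$$\sup_{\Omega_0}w_\alpha^q\lesssim_K\lambda^{d/2}\min(\mathcal N^2,K^{-k}),\qquad\int_{\Omega_0}G_\alpha\lesssim_K\|f_\alpha\|_2^2.$$
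It therefore suffices to prove
$$\Lambda_j\le C_\varepsilon K^\varepsilon\Lambda_{j-1},\qquad1\le j\le k,\tag{6.1}$$
with $C_\varepsilon$ independent of $K$, and then to take $K^\varepsilon\ge C_\varepsilon$. All constants in the rest of the proof are independent of $K$.

Fix $\tau\subset\tau_1$ of level $j\ge1$, and let $\alpha$ now run over its children. Write $\sigma=\sigma_j\le K^{-2}$ and $\ell=\ell_j\le K^{-4}$. In the coordinates adapted to $\xi_\tau$, tile space by boxes
$$\Box=(t_*,y_*)+[0,K^2\ell)\times[0,K^2/(\lambda\sigma))^d .$$
Fix a box that meets $\Omega_j$, and let $z_*$ be its corner. Rescale by
$$t=t_*+\ell s,\qquad y=y_*+\frac X{\lambda\sigma},\qquad\xi=\xi_\tau+\sigma\eta .$$
We work in the region $|s|,|X|\lesssim K^2$. In the original coordinates it has diameter $O(K^2\ell)=O(K^{-2j})$, so it lies in $\Omega_{j-1}$ if $K$ is large.

**Step 1: freezing the phase.** Let $A=\partial_tR(t_*,y_*,0)$. By (2.1),
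$$\begin{aligned}\lambda\big(\phi(z,\xi)-\phi(z_*,\xi)\big)&=c(z)+X\cdot\eta+\frac1{2\ell}\big(R(t,y,\sigma\eta)-R(t_*,y_*,\sigma\eta)\big)\eta\cdot\eta\\&=c(z)+X\cdot\eta+\frac s2A\eta\cdot\eta+\mathcal E.\end{aligned}\tag{6.2}$$
For $|\eta|\lesssim1$, the error $\mathcal E$ and its $\eta$-derivatives are $O(\sigma|X|+\sigma|s|+\ell s^2)=O(1)$.

Take $h_\alpha(\eta)=\lambda^{d/2}\sigma^de^{i\lambda\phi(z_*,\xi)}f_\alpha(\xi)$ in §5. By (3.2), throughout our region,
$$G_\tau\approx\Gamma,\qquad G_\alpha\approx\Gamma_\alpha.\tag{6.3}$$
Differentiating (6.2) at $\eta_\alpha$ also shows that
$$X+sA\eta_\alpha=\text{const}+O(1)\quad\text{along each }\xi_\alpha\text{-ray.}\tag{6.4}$$

**Step 2: the weight is nearly constant in one direction.** With $\mathcal B$ as in (2.2), write
$$\sigma^{-1}\mathcal B(z_*)(\xi_{\tau_2}-\xi_\tau)=v_0\nu,\qquad|\nu|=1,\quad v_0>0.$$
Admissibility gives $v_0\gtrsim K\sigma_k/\sigma$. Along the $\xi_{\tau_2}$-rays in our region,
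$$\frac{dX}{ds}=v_0\big(\nu+O(K^2\ell)\big).$$

For $|b|\le K$, put $s_b=b/v_0$. Then $|s_b|\lesssim\sigma/\sigma_k\le1$. Since $K^3\ell\le1$, the $\xi_{\tau_2}$-ray from $(s,X)$ reaches $(s+s_b,\,X+b\nu+O(1))$. The elapsed $t$-time is $\ell|s_b|\lesssim(\lambda\sigma\sigma_k)^{-1}$.

Every cube $\tau'$ occurring in $W_j$ satisfies $\sigma+|\xi_{\tau_2}-\xi_{\tau'}|\lesssim\sigma_k$. So Lemma 4(b),(c) give
$$W_j(s+s_b,X+b\nu)\approx W_j(s,X).$$
The $\xi_\tau$-rays are the lines $X=\text{const}$, so $w_\tau(s,X)^q=\int_{-2}^2W_j(s+s',X)\,ds'$. It follows that (5.1) holds for $w=w_\tau1_\Box$ and
$$w^*(s,X)^q=C\,1_{\{0\le s<K^2,\ |X|\le CK^2\}}\int_{|s'|\le C}W_j(s+s',X)\,ds' .$$

**Step 3: tube averages give the next weight.** Let $T\in\mathbb T_\alpha$ meet $\{w^*\neq0\}$. Let $z\in T$, and let $(s,X(s))$ be the $\xi_\alpha$-ray through $z$. By (6.4), the slice of $T$ at time $s$ lies within $O(K)$ of $X(s+s')$ for all $|s'|\le C$. Applying Lemma 4(d) to each term of $W_j$, we get
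$$\begin{aligned}\operatorname*{avg}_T\,(w^*)^q&\lesssim K^{-2}\int_{-C}^{K^2+C}\ \operatorname*{avg}_{|X-X(s)|\le C'K}W_j(s,X)\,ds\\&\lesssim K^{-2}\int_{-C}^{K^2+C}W_{j-1}(s,X(s))\,ds\ \le\ w_\alpha(z)^q .\end{aligned}$$
The last inequality uses $\ell_{j-1}=K^2\ell$ and $K^2\ge C$.

All such tubes lie in $\Box^*=\{0\le s<K^2,\ |X|\le C''K^2\}$. Proposition 6 and (6.3) now give
$$\int_\Box G_\tau w_\tau\le C_\varepsilon K^\varepsilon\sum_\alpha\int_{\Box^*}G_\alpha w_\alpha .$$
This also holds for the measure $dz$, which is comparable to a constant multiple of $ds\,dX$. The sets $\Box^*$ have bounded overlap and lie in $\Omega_{j-1}$. Summing over $\Box$ and $\tau$ proves (6.1). ∎

## 7. Proof of Theorem 2

### The upper bound

First let $n\ge3$ and $p=p_*=2+4/n$. Fix $0<\varepsilon<2/(3n)$, and fix $K$ as in Proposition 7. Put
$$B_k(z)=\max\ \min\big(|u_{\tau_1}(z)|,|u_{\tau_2}(z)|\big),$$
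where the maximum is over admissible pairs of level $k$, and is $0$ if there are none. We claim that
$$|u(z)|\lesssim_K\sum_{k=0}^JB_k(z)+\max_{\alpha\text{ of level }0}|u_\alpha(z)|.\tag{7.1}$$

Call a set of level $k$ cubes a *cluster* if its set of centres has diameter at most $3K^2\sigma_k$. A cluster has $O_K(1)$ elements. In a given cluster, choose $\tau_1$ maximizing $|u_\tau(z)|$. The cubes with $|\xi_\tau-\xi_{\tau_1}|\ge K\sigma_k$ contribute $O_K(B_k(z))$ to the sum of $u_\tau(z)$ over the cluster.

If $k\ge1$, the children of the remaining cubes form a single cluster of level $k-1$, and we repeat. If $k=0$, the remaining cubes contribute $O_K(\max_\alpha|u_\alpha(z)|)$. Starting from each of the $O_K(1)$ level $J$ cubes proves (7.1).

Each cube belongs to $O_K(1)$ admissible pairs, so Proposition 7 gives
$$\int B_k^{p_*}\lesssim_KK^{2\varepsilon k}\lambda^{d/n}\min(\mathcal N^2,K^{-k})^{2/n}\le K^{-\varepsilon k}\lambda^{d/n}\mathcal N^{4/n-6\varepsilon}.$$
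For the last term in (7.1), apply (3.3) and (3.4) along $\xi_\alpha$-rays. This gives $G_\alpha\lesssim_K\lambda^{d/2}\mathcal N^2$ on $|z|<r$, and therefore
$$\sum_\alpha\int|u_\alpha|^{p_*}\lesssim_K\lambda^{d/n}\mathcal N^{4/n}\sum_\alpha\int_{|z|<r}G_\alpha\lesssim_K\lambda^{d/n}\mathcal N^{4/n}.$$

We have $d/n=p_*\delta(p_*)$ and $4/n=p_*\kappa(p_*)$. Taking $L^{p_*}$ norms in (7.1) and summing the geometric series proves the bound at $p_*$, after renaming $\varepsilon$. For $n=2$, the bound at $p_*=4$ holds with $\varepsilon=0$ by Theorem 1.

The functions $\delta$ and $\kappa$ are affine in $1/p$ on each of $[2,p_*]$ and $[p_*,p_c]$, and $\kappa(2)=\kappa(p_c)=0$. Hölder's inequality and (1.1) therefore give all the remaining exponents.

### Sharpness

Suppose that $\|e_\lambda\|_p\lesssim\lambda^{\delta(p)}\mathcal N^{\kappa}$ for some $\kappa>0$.

On the flat torus, normalized exponentials have $\|e_\lambda\|_p\approx1$ and $\mathcal N\approx\lambda^{-d/4}$. Since $\delta(p)=\frac d4(1-\frac2p)$, we must have $\kappa\le1-2/p$.

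On $S^n$, the normalized zonal harmonic with pole $x_0$ satisfies $|e_\lambda(x)|\lesssim\operatorname{dist}(x,\{\pm x_0\})^{-d/2}$. It also satisfies $|e_\lambda|\approx\lambda^{d/2}$ within distance $c/\lambda$ of $x_0$. Hence $\mathcal N^2\lesssim\lambda^{-1/2}\log\lambda$, while
$$\|e_\lambda\|_p\gtrsim\lambda^{\frac d2-\frac np}=\lambda^{\delta(p)}\,\lambda^{-\frac14\left(\frac{2(n+1)}p-d\right)}.$$
So we must have $\kappa\le2(n+1)/p-(n-1)$. ∎
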